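# Estimating the distance between two quantum states: One copy does the work of $\log^4 d$

Claude

*Autonomous unpublished manuscript*

## Abstract

Trace distance and fidelity are the standard measures of how well two quantum states can be told apart. For two unknown states of dimension $d$, tomography estimates both to accuracy $\varepsilon$ from $O(d^2/\varepsilon^2)$ copies. Recent work has beaten tomography for the spectrum and entropy of a single state, but the distance between two noncommuting states is not a function of their spectra.

We show that the number of copies necessary and sufficient to estimate either quantity is
$$\Theta\!\left(\frac{d^2}{\varepsilon^2\log^2 d+\varepsilon^4\log^4 d}\right),$$
for every $d\ge2$ and every $\varepsilon$ below a universal constant. At fixed accuracy this is $\log^4 d$ times fewer than tomography needs. For states of rank at most $r$, the same holds with $r$ in place of $d$.

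The estimator uses the device with which Orlitsky, Suresh and Wu predicted the number of unseen species: an alternating series is cut off at a random place, so that the truncation errors cancel. Here the series is that of a matrix inverse, and its smoothed version serves as a preconditioner for counting eigenvalues.

## 1 Introduction

Comparing two states is a basic task in quantum information, used to benchmark devices and to assess state discrimination and cryptographic security. The usual figures of merit for density matrices $\rho,\sigma$ on $\mathbb C^d$ are the *trace distance* and the *fidelity*,
$$T(\rho,\sigma)=\tfrac12\|\rho-\sigma\|_1=\operatorname{tr}(\rho-\sigma)_+,\qquad F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1 .$$
The problem is to estimate them by measuring $n$ copies of each state.

The direct method is to learn both states. With optimal tomography [HHJ+17, OW16, PSTW25], the resulting error is at most of order
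$$t\overset{\rm def}{=}\frac{d}{\sqrt n}.$$
This guarantee is useful only for $t\lesssim1$.[^1] We ask how large $t$ can be while the distance remains estimable.

[^1]: We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Logarithms are natural unless a base is shown.

Classically, distances are cheaper than distributions. Learning a distribution on $d$ symbols takes order $d$ samples, whereas total variation distance can be estimated from order $d/\log d$ [VV11, JHW18].

A quantum counterpart was found recently for properties of one state. Pelecanos, Spilecki, Tang and Wright [PSTW26] estimated the spectrum from $o(d^2)$ copies. Bakshi, Singh and Tan [BST26] then attained the optimal bound $O(d^2/(\varepsilon^2\log^2d+\varepsilon^4\log^4d))$, and Chen, Gao and Wang [CGW26] treated the von Neumann entropy.

For two states, testing whether $\rho=\sigma$ takes only $\Theta(d/\varepsilon^2)$ copies [BOW19]. Estimation is much harder. Nearly quadratic lower bounds were proved for the spectrum by Fanizza, O'Donnell and Wadhwa [FOW26], and for many properties, including $T$ and $F$, by Wang [W26]. The best upper bounds we know of are $O(d^2/\varepsilon^2)$ from tomography and its low-rank form $O(r^2/\varepsilon^2)$ [LT26]. These results leave open whether two arbitrary states can be compared with $o(d^2)$ copies, and what the exact order is.

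## 2 Approach and results

We show that both quantities can be estimated consistently as long as $t=o(\log^2d)$, and no further.

### 2.1 A smoothed geometric series

Put $\Delta=\rho-\sigma$ and $\tau=\rho+\sigma$. Let $n_+(A)$ be the number of positive eigenvalues of a Hermitian matrix $A$. By Sylvester's law of inertia,
$$T=\int_0^\infty n_+(\Delta-\theta)\,d\theta=\int_0^\infty n_+\big(w_\theta^{1/2}(\Delta-\theta)w_\theta^{1/2}\big)\,d\theta$$
for any positive definite matrices $w_\theta$. Since $-\tau\preceq\Delta\preceq\tau$, the choice $w_\theta=(\tau+\theta+1/d)^{-1}$ makes the last matrix a contraction. Its positive eigenvalues can then be counted approximately by a polynomial of low degree. The identity is exact for every $w_\theta$, so the inverse is needed only to within a constant factor.

Traces of polynomials in $\rho,\sigma$ have unbiased estimators, which suggests expanding the inverse as
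$$\frac1{1+y}=\sum_{i\ge0}(-y)^i .$$
We will see that the variance is controlled by the behavior of this function at distance about $t$ from the positive axis. For $t>1$ that region contains the pole. A fixed truncation removes the pole, but is very inaccurate for large $y$.

Orlitsky, Suresh and Wu [OSW16] met the same conflict for the Good–Toulmin series [GT56], and resolved it by averaging over a random cutoff $L$. Following them, define
$$h(y)=\mathbb E\sum_{i=0}^{L}(-y)^i=\sum_{i\ge0}(-y)^i\,\mathbb P(L\ge i)=\frac{1-\mathbb E(-y)^{L+1}}{1+y}.$$
A Poisson cutoff would make $h$ grow exponentially along the negative axis. We use a thinner tail:
$$\mathbb P(L=j)=\frac{3^{2j+3}}{Z\,(2j+3)!}\quad(j\ge0),\qquad Z=\sinh3-3>7 .$$
Summing the series gives the entire function
$$h(y)=\frac{\sinh3-q(y)}{Z(1+y)},\qquad q(y)=\frac{\sin(3\sqrt y)}{\sqrt y}.\tag{1}$$
The alternating errors add up to a bounded function on the positive axis, and $h$ grows only like $e^{3\sqrt{|y|}}$ elsewhere.

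Counting eigenvalues with a polynomial of degree $O(k)$ now has bias $O(1/k)$ and inflates the variance by $e^{O(k\sqrt t)}$. Taking $k\asymp\log d/\sqrt t$ gives error $O(\sqrt t/\log d)$.

### 2.2 Main results

Throughout, $d\ge2$, $n\ge1$, $\ell=\log d$, and
$$\psi(n,d)=\min\left\{1,\ \frac{t}{\ell^2},\ \frac{t^2}{\ell^2}\right\}.$$
Changing $n$ or $d$ by a constant factor changes $\psi$ by at most a constant factor.

**Theorem 1.** There are measurements on $n$ copies of each state, with outcomes $\hat T$ and $\hat F$, such that for all $\rho,\sigma$ on $\mathbb C^d$,
$$\mathbb E(\hat T-T)^2\lesssim\psi(n,d),\qquad \mathbb E(\hat F-F)^2\lesssim\psi(n,d).$$

The bound cannot be improved.

**Theorem 2.** There is a universal $c>0$ with the following property. For any estimator of $T$ or of $F$ from $n$ copies of each state, some pair $\rho,\sigma$ on $\mathbb C^d$ makes its error at least $c\sqrt{\psi(n,d)}$ with probability greater than $1/3$.

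Solving $\psi\asymp\varepsilon^2$ for $n$ gives the copy complexity, summarized in Table 1.

**Corollary 1.** For $\varepsilon$ below a universal constant, the number of copies needed to estimate $T$ or $F$ within $\varepsilon$, with probability $2/3$, is
$$\Theta\!\left(\frac{d^2}{\varepsilon^2\log^2d+\varepsilon^4\log^4d}\right).$$
If both states have rank at most $r$, where $2\le r\le d$, the same holds with $r$ in place of $d$.

| Accuracy | Tomography | Optimal number of copies |
|---|---|---|
| fixed $\varepsilon$ | $O(d^2)$ | $\Theta(d^2/\log^4d)$ |
| $\varepsilon\ge1/\log d$ | $O(d^2/\varepsilon^2)$ | $\Theta(d^2/(\varepsilon^4\log^4d))$ |
| $\varepsilon\le1/\log d$ | $O(d^2/\varepsilon^2)$ | $\Theta(d^2/(\varepsilon^2\log^2d))$ |

*Table 1: Copies needed to estimate trace distance or fidelity.*

The rate is the same as for the spectrum of one state, so noncommutativity costs only a constant factor. Our contribution is Theorem 1. Lower bounds of the type in Theorem 2 appear in [W26]; we give a full proof so that the matching rate can be checked here. Our measurements are collective, and we make no claim about their circuit complexity.

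Section 3 describes the sampling models and the two results we import. Sections 4 and 5 treat trace distance in a Poisson model. Section 6 extends this to fixed sample size, fidelity and low rank. Section 7 proves the lower bound.

## 3 Sampling models

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. Scalars stand for multiples of the identity.

**Fixed size.** We receive $\rho^{\otimes n}\otimes\sigma^{\otimes n}$. This is the model of Theorems 1 and 2.

**Poisson.** For a matrix $\omega\succeq0$, we receive $\mathrm{poi}(n\operatorname{tr}\omega)$ copies of $\omega/\operatorname{tr}\omega$. Equivalently, we receive the state
$$\Gamma_n(\omega)=e^{-n\operatorname{tr}\omega}\bigoplus_{m\ge0}\frac{n^m}{m!}\,\omega^{\otimes m}.$$

We use two known results, both only in Section 6.

**Fact 1** ([OW16, Theorem 1.2]). There is a measurement on $n$ copies of a state $\rho$ on $\mathbb C^d$ whose outcome is a density matrix $\hat\rho$ with $\mathbb E\|\hat\rho-\rho\|_F^2\le4d/n$.

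**Fact 2** (Random purification [TWZ25, PSTW25]). For all $n$ and $r\le D$, there is a channel with the following property. For every state $\omega$ on $\mathbb C^D$ of rank at most $r$, it maps $\omega^{\otimes n}$ to $\mathbb E(\Psi\Psi^*)^{\otimes n}$, where $\Psi\in\mathbb C^D\otimes\mathbb C^r$ is a uniformly random purification of $\omega$.

## 4 Preliminaries and the Poisson model

Let $\omega\succeq0$ be a $D\times D$ matrix with $\operatorname{tr}\omega\le1$. Call a function $g$ on $D\times D$ complex matrices *admissible* if it is entire, real on Hermitian matrices, and satisfies $|g(X)|\le Ce^{C\|X\|}$ for some $C$. Its Taylor series at $0$ and at $\omega$ have the form
$$g(X)=\sum_k\operatorname{tr}(G_kX^{\otimes k}),\qquad g(\omega+X)=\sum_j\operatorname{tr}(g_jX^{\otimes j}),$$
with unique Hermitian $G_k,g_j$ that commute with permutations of the tensor factors.

### 4.1 The quantum Good–Toulmin estimator

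Given $m$ copies, measure the observable
$$\hat g=\sum_{k\le m}n^{-k}\sum_{i_1,\dots,i_k\ \text{distinct}}(G_k)_{i_1\dots i_k},$$
where the subscripts name the copies on which $G_k$ acts. The next lemma is a Poisson version of the quantum Efron–Stein decomposition used in [BOW19].

**Lemma 1.** For admissible $g$, under $\Gamma_n(\omega)$,
$$\mathbb E\hat g=g(\omega),\qquad \operatorname{Var}\hat g=\sum_{j\ge1}\frac{j!}{n^j}\operatorname{tr}(\omega^{\otimes j}g_j^2).$$

*Proof.* The map $g\mapsto\hat g$ is linear. For $g(X)=e^{n\operatorname{tr}AX}$ it gives $\hat g=(I+A)^{\otimes m}$, whose mean is $g(\omega)$. If also $f(X)=e^{n\operatorname{tr}BX}$, then
$$\operatorname{tr}\big(\Gamma_n(\omega)\hat g\hat f\big)=g(\omega)f(\omega)\,e^{n\operatorname{tr}\omega AB}=\sum_{j\ge0}\frac{j!}{n^j}\operatorname{tr}(\omega^{\otimes j}g_jf_j),$$
because $g_j=g(\omega)n^jA^{\otimes j}/j!$, and likewise for $f_j$.

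Compare homogeneous parts in $A$ and $B$. Since the powers $(\operatorname{tr}AX)^k$ span all polynomials, the mean and the bilinear identity hold for polynomials.

For admissible $g$, Cauchy's estimates give $\|G_k\|\le C_1^{k+1}/k!$ for some $C_1$. Hence $\|\hat g\|\le C_1(1+C_1/n)^m$ and $\|g_j\|\le C_2^{j+1}/j!$, uniformly over Taylor truncations of $g$. Dominated convergence finishes the proof. ∎

For $D=1$ and $A=-x$, the observable $(I+A)^{\otimes m}$ is the Good–Toulmin coefficient $(1-x)^m$.

### 4.2 A general variance bound

A *chain* of length $j$ is a map $X\mapsto C_0XC_1\cdots XC_j$, and its *weight* is $\prod_i\|C_i\|$. For a matrix-valued analytic function $\Phi$, consider the degree-$j$ term of $X\mapsto\Phi(\omega+X)$. Let $[\Phi]_j$ be the infimum of the total weight of sums or integrals of chains that represent it. For $\eta>0$, put
$$N_\eta(\Phi)=\sum_{j\ge0}\eta^j[\Phi]_j .$$
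Concatenating chains shows that $N_\eta$ is submultiplicative.

For scalar $g$ and $j\ge1$, define $\gamma_j(g)$ in the same way from the *closed chains* $\operatorname{tr}(B_1X\cdots B_jX)$, which have weight $\prod_i\|B_i\|$. Merging $C_j$ with $C_0$ gives $\gamma_j(\operatorname{tr}\Phi)\le[\Phi]_j$, with no dimensional factor.

**Lemma 2.** Let $s=2/\sqrt n$. Suppose that $g$ is admissible and
$$\gamma_j(g)\le M\eta^{-j}e^{\alpha\eta/s}\qquad\text{for all } j\ge1,\ \eta\ge s .$$
If $\alpha\|\omega\|\le1$, then $\operatorname{Var}\hat g\le7M^2e^{2\alpha}$.

*Proof.* Put $b=\|\omega\|$. Consider one closed chain of length $j$ with all $\|B_i\|\le1$. It equals $\operatorname{tr}(U_\pi(B_1\otimes\cdots\otimes B_j)X^{\otimes j})$, where $U_\pi$ permutes the factors by a $j$-cycle $\pi$.

Let $K$ be the average of this kernel over conjugation by all permutations. Then $K$ is an average of terms $U_{\pi'}\bigotimes_iB_i'$ with $\|B_i'\|\le1$, where $\pi'$ is uniform over the $(j-1)!$ cycles of length $j$.

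A pair of such terms contributes to $\operatorname{tr}(\omega^{\otimes j}K^*K)$ the quantity
$$\operatorname{tr}\Big(U_{\pi'^{-1}\pi''}\bigotimes_iB_i''\,\omega\,B_i'^*\Big).$$
This is a product of one trace for each cycle of $\pi'^{-1}\pi''$. A cycle of length $l$ contributes at most $\|\omega\|_1\|\omega\|^{l-1}\le b^{l-1}$ in modulus. Therefore
$$\operatorname{tr}(\omega^{\otimes j}K^*K)\le\frac1{(j-1)!}\sum_{\pi\in S_j}b^{\,j-\mathrm{cyc}(\pi)}=\frac1{(j-1)!}\prod_{i=0}^{j-1}(1+ib).$$

The square root of the left side is a seminorm in $K$, and $g_j$ is a combination of such symmetrized kernels. Lemma 1 thus gives
$$\operatorname{Var}\hat g\le\sum_{j\ge1}j\,n^{-j}(1+jb)^j\,\gamma_j(g)^2 .$$
In the $j$th term choose $\eta=s\sqrt{1+jb}$. Since $2\alpha\sqrt{1+jb}\le2\alpha+j$, the sum is at most $M^2e^{2\alpha}\sum_jj(e/4)^j\le7M^2e^{2\alpha}$. ∎

Lemma 2 reduces estimation to approximation. We need a $g$ that is close to the target and grows moderately under perturbations of size $1/\sqrt n$.

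### 4.3 Relation to spectrum estimation

Polynomial approximation is the standard route to nonsmooth functionals [LNS99, CL11, WY19, JHW18]. The quantum estimators of [PSTW26, BST26, CGW26] apply it to the eigenvalues of one matrix. The $\log^4d$ gain there comes from the better resolution of polynomials near the endpoint $0$ of the spectrum.

For trace distance, the singularity of $x_+$ lies in the interior of the spectrum of $\Delta$, so that advantage is absent. Positivity enters only through $-\tau\preceq\Delta\preceq\tau$, and $\tau$ need not commute with $\Delta$. The congruence in Section 2.1 lets us exploit this inequality without a common eigenbasis. Preconditioned eigenvalue counts are also used in numerical linear algebra [VY16].

## 5 Results for the Poisson model

In this section, each state is a known part plus an unknown part with no large eigenvalue:
$$\rho'=\rho_0+2\omega_1,\qquad\sigma'=\sigma_0+2\omega_2,\qquad\omega=\omega_1\oplus\omega_2 .$$
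The four $d\times d$ matrices $\rho_0,\sigma_0,2\omega_1,2\omega_2$ are positive semidefinite with trace at most $1$. The matrices $\rho_0,\sigma_0$ are known, we observe $\Gamma_n(\omega)$, and $\|\omega\|\le1/\ell$. The target is $\operatorname{tr}\Delta_+$, where now $\Delta=\rho'-\sigma'$ and $\tau=\rho'+\sigma'$.

**Theorem 3.** In this model, $\operatorname{tr}\Delta_+$ can be estimated with mean-square error $\lesssim\psi(n,d)$.

For a $2d\times2d$ matrix $X$ with diagonal blocks $X_1,X_2$, put
$$\Delta(X)=\rho_0-\sigma_0+2X_1-2X_2,\qquad\tau(X)=\rho_0+\sigma_0+2X_1+2X_2 .$$
These maps are affine and take the values $\Delta,\tau$ at $\omega$. Their linear parts have weight at most $4$.

### 5.1 How far a fixed cutoff goes

When $t\le1$, it suffices to cut off the Fourier representation of $x_+$, as in [LNS99].

**Lemma 3.** There is an estimator of $\operatorname{tr}\Delta_+$ with mean-square error $\lesssim t^2/\ell^2$.

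*Proof.* Let $\kappa=\ell\sqrt n/16$, and define
$$f(x)=\frac x2+\frac1\pi\int_0^\kappa\frac{1-\cos\xi x}{\xi^2}\,d\xi,\qquad g(X)=\operatorname{tr}f(\Delta(X)).$$
The function $g$ is admissible. For real $x$ we have $0\le x_+-f(x)\le2/(\pi\kappa)$ and $|f'(x)|\le2$. So the bias of $\hat g$ is at most $d/\kappa$.

The linear term of $g$ is $2\operatorname{tr}(f'(\Delta)(X_1-X_2))$, so $\gamma_1(g)\le8$. Since $\Delta$ is Hermitian, the Dyson series gives $[e^{\pm i\xi\Delta(\cdot)}]_j\le(4\xi)^j/j!$. Integrating over $\xi$ for $j\ge2$, we obtain for all $j\ge1$ and $\eta>0$
$$\gamma_j(g)\le\frac2\kappa\,\frac{(4\kappa)^j}{j!}\le\frac2\kappa\,\eta^{-j}e^{4\kappa\eta}.$$
Lemma 2 applies with $M=2/\kappa$ and $\alpha=4\kappa s=\ell/2$. It gives $\operatorname{Var}\hat g\le28d/\kappa^2$. The mean-square error is therefore $\lesssim d^2/\kappa^2\asymp t^2/\ell^2$. ∎

This bound is trivial once $t$ exceeds $\log d$. The rest of the section reaches $\log^2d$.

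### 5.2 The randomly truncated inverse

Two properties of the function $h$ in (1) are needed. The first is that it is a good enough inverse.

**Lemma 4.** For $y\ge0$,
$$\frac1{1+y}\le h(y)\le\min\left\{1,\frac2{1+y}\right\}.$$

*Proof.* We have $(1+y)h(y)=1+(3-q(y))/Z$. Also $0\le3-q(y)\le\min\{6,9y/2\}$ and $Z>7$. ∎

The second is that it is stable under noncommuting perturbations, even after its decay is factored out.

**Lemma 5.** Let $A\succeq0$, $S=(I+A)^{1/2}$ and $\beta\ge2$. For $j\ge1$, the degree-$j$ term of $Y\mapsto S\,h(A+Y)\,S$ is an integral of chains of total weight at most $e^{3\beta}\beta^{-2j}$.

*Proof.* Put $R_z=(z-A)^{-1}$. By Cauchy's formula the term equals
$$\frac1{2\pi i}\oint h(z)\,SR_z(YR_z)^jS\,dz,$$
where the contour surrounds $-1$ and the spectrum of $A$. Split $h$ according to (1). The summand $\sinh3/(Z(1+z))$ contributes zero, as one sees by expanding the contour to infinity.

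For the other summand, move the contour to the parabola $z=(\xi+i\beta)^2$, $\xi\in\mathbb R$. On and inside this parabola, $|q(z)|\le e^{3\beta}|z|^{-1/2}$. Hence a distant vertical segment that closes it contributes nothing in the limit.

For $z$ on the parabola and $x\ge0$,
$$|z-x|=|\xi-\sqrt x+i\beta|\,|\xi+\sqrt x+i\beta|\ge\beta\sqrt{x+\beta^2}.$$
Thus $\|R_z\|\le\beta^{-2}$ and $\|SR_z\|=\|R_zS\|\le\beta^{-1}$. Each chain has two end factors and $j-1$ middle factors, so its weight is at most $\beta^{-2j}$.

Finally, $|z|=\xi^2+\beta^2\ge4$, so $|1+z|\ge\frac34|z|$, and $|dz|=2|z|^{1/2}d\xi$. Therefore
$$\frac1{2\pi Z}\int\frac{|q(z)|}{|1+z|}\,|dz|\le\frac{4e^{3\beta}}{3\pi Z}\int_{\mathbb R}\frac{d\xi}{\xi^2+\beta^2}\le e^{3\beta}.\qquad∎$$

### 5.3 The smoothed estimator

Let $k$ be odd, and let $T_k$ be the Chebyshev polynomial of degree $k$. Let $p$ be the probability density on $[-2,2]$ proportional to the polynomial $(T_k(v/2)/v)^4$.

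On $[-1,1]$ we have $|T_k(x)|=|\sin(k\arcsin x)|\le\min\{1,k|x|\}$. Moreover $|T_k(x)|\gtrsim k|x|$ when $|x|\le1/k$. It follows that
$$\int_{-2}^2|v|\,p(v)\,dv\lesssim\frac1k .\tag{2}$$
Our approximate step function is
$$\varphi(x)=\int_{-1}^x(1+v)\,p(v)\,dv .$$
It is a polynomial of degree at most $4k$, and the absolute values of its coefficients sum to $e^{O(k)}$. Its double zero at $-1$ prevents the many small eigenvalues of $\tau$ from adding to the bias at large thresholds.

For $\theta\ge0$, put $u=\theta+1/d$ and define
$$H_\theta(X)=(\Delta(X)-\theta)\,\frac1u\,h\!\left(\frac{\tau(X)}u\right),\qquad g(X)=\int_0^4\operatorname{tr}\varphi(H_\theta(X))\,d\theta .$$
The function $g$ is admissible. It is real on Hermitian matrices because $\operatorname{tr}(AB)^j$ is real for Hermitian $A,B$. Our estimator is $\hat g$.

**Lemma 6 (Bias).** $|g(\omega)-\operatorname{tr}\Delta_+|\lesssim1/k$.

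*Proof.* Put $w=u^{-1}h(\tau/u)$ and $\bar\tau=\tau+1/d$, so that $\operatorname{tr}\bar\tau\le5$. Lemma 4 gives
$$w\preceq2(\tau+u)^{-1},\qquad w^{-1}=\theta+E_\theta\quad\text{with }0\preceq E_\theta\preceq\bar\tau .$$
The matrix $H_\theta(\omega)$ is similar to the Hermitian matrix $K_\theta=w^{1/2}(\Delta-\theta)w^{1/2}$. Since $-(\tau+u)\preceq\Delta-\theta\preceq\tau+u$, we have $\|K_\theta\|\le2$.

For $v>-1$, let $m_\theta(v)$ count the eigenvalues of $K_\theta$ above $v$. For $v<-1$, let it count those below $v$. The definition of $\varphi$ gives
$$g(\omega)=\int_{-2}^2p(v)I(v)\,dv,\qquad I(v)=|1+v|\int_0^4m_\theta(v)\,d\theta .$$
By (2), it suffices to prove that
$$|I(v)-\operatorname{tr}\Delta_+|\le5|v|.\tag{3}$$
Note that $K_\theta-v$ is congruent to $\Delta-vE_\theta-(1+v)\theta$. Note also that $\operatorname{tr}\Delta_+\le2$ and $\operatorname{tr}(-\Delta)_+\le2$.

Suppose first that $v>-1$. The law of inertia and monotonicity of eigenvalues give
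$$n_+\big(\Delta-|v|\bar\tau-(1+v)\theta\big)\le m_\theta(v)\le n_+\big(\Delta+|v|\bar\tau-(1+v)\theta\big).$$
Integrating the upper bound gives $I(v)\le\operatorname{tr}(\Delta+|v|\bar\tau)_+\le\operatorname{tr}\Delta_++5|v|$.

If $v\ge-1/2$, the lower bound vanishes for $\theta\ge4$, because $\Delta\preceq2$. Integrating it gives $I(v)\ge\operatorname{tr}(\Delta-|v|\bar\tau)_+\ge\operatorname{tr}\Delta_+-5|v|$. If $v<-1/2$, the same conclusion follows from $I(v)\ge0$.

Suppose now that $v<-1$. Then $vE_\theta\preceq0$, so $m_\theta(v)\le n_+(-\Delta-|1+v|\theta)$. Hence $0\le I(v)\le2$, which again implies (3). ∎

**Lemma 7 (Variance).** There is a universal $C_0$ such that, if $t\ge1$ and $C_0k\sqrt{2t}\le\ell/2$, then $\operatorname{Var}\hat g\lesssim\ell^2/d$.

*Proof.* Fix $\theta$, and let $S=(I+\tau/u)^{1/2}$. This matrix is fixed at the base point $\omega$ and is used only in the analysis. Write $S^{-1}H_\theta(X)S=\Phi_1(X)\Phi_2(X)$, where
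$$\Phi_1(X)=u^{-1}S^{-1}(\Delta(X)-\theta)S^{-1},\qquad\Phi_2(X)=S\,h(\tau(X)/u)\,S .$$

Let $y\ge1$. The affine map $\Phi_1$ has $[\Phi_1]_0\le1$ and $[\Phi_1]_1\le4/u$. Hence $N_{uy}(\Phi_1)\le1+4y$.

Lemma 4 gives $[\Phi_2]_0\le2$. Lemma 5 with $\beta=3\sqrt y$ then gives
$$N_{uy}(\Phi_2)\le2+e^{9\sqrt y}\sum_{j\ge1}(4/9)^j\le2e^{9\sqrt y}.$$
So $N_{uy}(\Phi_1\Phi_2)\le e^{12\sqrt y}$. By submultiplicativity, $N_{uy}(\varphi(\Phi_1\Phi_2))\le e^{C_0k\sqrt y}$ for a universal $C_0$.

Let $\eta\ge s=2t/d$, and take $y=\eta d\ge2$. Traces are invariant under similarity, and $ud=1+\theta d\ge1$. So for $j\ge1$,
$$\gamma_j\big(\operatorname{tr}\varphi(H_\theta)\big)\le(ud\,\eta)^{-j}e^{C_0k\sqrt{\eta d}}\le\frac{\eta^{-j}}{1+\theta d}\,e^{C_0k\sqrt{2t}\,\eta/s}.$$
After integrating over $\theta$, Lemma 2 applies with $M=\log(1+4d)/d$ and $\alpha=\ell/2$. Thus $\operatorname{Var}\hat g\le7M^2d\lesssim\ell^2/d$. ∎

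*Proof of Theorem 3.* For $t\le1$, use Lemma 3. For $t>1$, let $k$ be the largest positive odd integer with $C_0k\sqrt{2t}\le\ell/2$. If there is none, then $\psi\asymp1$ and we output $0$. Otherwise Lemmas 6 and 7 bound the mean-square error by a constant times
$$\frac1{k^2}+\frac{\ell^2}d\lesssim\frac t{\ell^2}.\qquad∎$$

## 6 Extensions to other models

### 6.1 Fixed sample size and arbitrary states

We prove Theorem 1 for $T$. We may assume $t\le\ell^2$ and, after adjusting constants, use $3n$ copies of each state. The first step is to learn the large eigenvalues and project them out. This is the bucketing step of [PTTW26, PSTW26], in a very coarse form.

Apply Fact 1 to $n$ copies of $\rho$. Let $\Pi$ project onto the eigenspaces of $\hat\rho$ with eigenvalues below $1/\ell$, so that $I-\Pi$ has rank at most $\ell$. Put
$$\rho_0=\hat\rho-\Pi\hat\rho\Pi\succeq0,\qquad2\omega_1=\Pi\rho\Pi,\qquad\rho'=\rho_0+2\omega_1 .$$
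With $E=\hat\rho-\rho$, we have $\rho'-\rho=E-\Pi E\Pi$. This matrix has rank at most $2\ell$ and Frobenius norm at most $\|E\|_F$. Hence
$$\mathbb E\|\rho'-\rho\|_1^2\le8\ell d/n .$$
Treat $\sigma$ in the same way, with its own projector. Then $\mathbb E(\operatorname{tr}\Delta_+-T)^2\lesssim\ell d/n$.

By Markov's inequality, both Frobenius errors are at most $1/\ell$ except with probability $8d\ell^2/n$. When they are, $\|\omega\|\le1/\ell$.

To prepare $\Gamma_n(\omega)$, run $\mathrm{poi}(n)$ rounds. In each round, choose a fresh copy of $\rho$ or $\sigma$ by a fair coin and place it in the corresponding summand of $\mathbb C^d\oplus\mathbb C^d$. Measure the corresponding projector, and keep the copy if the outcome is $1$. Abort if more than $2n$ rounds are needed, which has probability at most $1/n$.

Apply Theorem 3 and clip the output to $[0,1]$. The mean-square error is at most a constant times
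$$\psi(n,d)+\frac{d\ell^2}n=\psi(n,d)+\frac{t^2\ell^2}d\lesssim\psi(n,d),$$
where the last step uses $t\le\ell^2$ and $\ell^6\lesssim d$. ∎

### 6.2 Fidelity

Fidelity is a trace distance on the purifying system. This is a consequence of Uhlmann's theorem [U76], and Fact 2 makes it available from copies.

**Lemma 8.** An estimator of $T$ in dimension $4d$ from $n$ copies of each state gives an estimator of $F$ in dimension $d$ from $2n$ copies of each state, with the same worst-case error guarantees.

*Proof.* Prepare $2n$ copies of $(\rho\oplus\sigma)/2$ on $\mathbb C^2\otimes\mathbb C^d$, and apply Fact 2. Conditionally on the random purification, we hold $2n$ copies of
$$\Psi=\tfrac1{\sqrt2}\big(e_1\otimes\Psi_1+e_2\otimes\Psi_2\big),$$
where $\Psi_1,\Psi_2\in\mathbb C^d\otimes\mathbb C^{2d}$ purify $\rho$ and $\sigma$.

Discard the register $\mathbb C^d$. The remaining state $\zeta$ on $\mathbb C^2\otimes\mathbb C^{2d}$ has off-diagonal block $Y/2$, where $Y=\operatorname{tr}_{\mathbb C^d}\Psi_1\Psi_2^*$. By Uhlmann's theorem,
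$$\|Y\|_1=\max_{U\text{ unitary}}|\langle\Psi_2,(I\otimes U)\Psi_1\rangle|=F(\rho,\sigma).$$
Applying $\operatorname{diag}(1,-1)$ to the first register of half the copies gives $n$ copies of a state $\zeta'$ with
$$\zeta-\zeta'=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}.$$
Thus $T(\zeta,\zeta')=F(\rho,\sigma)$ for every value of $\Psi$. ∎

This completes the proof of Theorem 1.

### 6.3 States of low rank

Suppose both ranks are at most $r$. We reduce the dimension to $2r$; reductions of this kind are due to Lowe and Tan [LT26].

Form $4n$ copies of $\zeta$ as above, now with a purifying register of dimension $2r$. The discarded register has marginal $(\rho+\sigma)/2$, so $\zeta$ has rank at most $2r$. Apply Fact 2 to $\zeta$, again with dimension $2r$.

The new purification is obtained from $\Psi$ by an isometry $V$ from the support of $\rho+\sigma$ into $\mathbb C^{2r}$. Discarding the first purifying register leaves copies of $(V\rho V^*\oplus V\sigma V^*)/2$. Measuring the register $\mathbb C^2$ gives at least $n$ copies of each summand, except with probability at most $1/n$.

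Isometries preserve $T$ and $F$. So Theorem 1 gives mean-square error $\lesssim\psi(n,2r)+1/n\lesssim\psi(n,r)$. The lower bound in Corollary 1 follows by applying Theorem 2 on an $r$-dimensional subspace.

## 7 Lower bounds

By Lemma 8, it suffices to treat fidelity in large dimension and both quantities in bounded dimension. We use priors with matching moments, as in [LNS99, CL11, WY19] and, for quantum states, [FOW26, W26]. The next lemma is proved in Appendix A.

**Lemma 9.** For every $k\ge1$ there are distributions $\nu_0,\nu_1$ on $[0,1]$ with the same first $k$ moments, with mean at most $3/(2k^2)$, and with
$$|\mathbb E_{\nu_0}\sqrt x-\mathbb E_{\nu_1}\sqrt x|\gtrsim1/k .$$

One eigenvalue drawn from such priors is hidden by a flat background.

**Lemma 10.** Let $a>0$, let $v$ be a uniformly random unit vector in $\mathbb C^{D+1}$, and let $\delta\in[-a,B]$ be independent of $v$, where $a\le B$. Suppose $nB^2\le aD/4$. If two laws for $\delta$ have the same first $k$ moments, then the corresponding states $\mathbb E\,\Gamma_n(aI+\delta vv^*)$ differ by at most $2^{1-k}$ in trace norm.

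*Proof.* Let $Y$ be the difference, and put $\Gamma_0=\Gamma_n(aI)$. Cauchy–Schwarz gives $\|Y\|_1^2\le\operatorname{tr}(\Gamma_0^{-1}Y^2)$. Summing over the number of copies gives
$$\operatorname{tr}\big(\Gamma_0^{-1}\,\Gamma_n(aI+\delta vv^*)\,\Gamma_n(aI+\delta'v'v'^*)\big)=\exp\big(n\delta\delta'|\langle v,v'\rangle|^2/a\big).$$
For independent uniform $v,v'$,
$$\mathbb E|\langle v,v'\rangle|^{2j}=\binom{D+j}{j}^{-1}\le\frac{j!}{D^j}.$$
Expanding the exponential therefore yields
$$\|Y\|_1^2\le\sum_{j>k}\Big(\frac n{aD}\Big)^j\big(\mathbb E_0\delta^j-\mathbb E_1\delta^j\big)^2\le4\sum_{j>k}4^{-j}\le4^{1-k}.\qquad∎$$

*Proof of Theorem 2.* If $d$ is bounded, then $\psi\lesssim1/n$. Take $\rho=\operatorname{diag}(p,1-p)$ and $\sigma=\operatorname{diag}(1,0)$, for which $T=1-p$ and $F=\sqrt p$. The usual two-point bound for a Bernoulli parameter near $1/2$ proves the claim.

Now let $d$ be large. Set $n'=40n$, $D=\lfloor(d-1)/2\rfloor$, $k=\lceil\log_2(20d)\rceil$, and
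$$B=\min\left\{\frac D{4n'},\ \frac1{4\sqrt{n'}},\ \frac{k^2}{6D}\right\},\qquad a=\min\left\{B,\frac1{4D}\right\}.$$
Then $n'B^2\le aD/4$ and $DB/k^2\asymp\psi(n,d)$.

Under hypothesis $i\in\{0,1\}$, draw $x_1/B,\dots,x_D/B$ independently from $\nu_i$. Put
$$\omega=U\operatorname{diag}(x_1,\dots,x_D,a,\dots,a)\,U^*\oplus z,$$
where $a$ is repeated $D$ times and $U$ is Haar distributed on the unitary group of $\mathbb C^{2D}$. The scalar $z=1-Da-D\,\mathbb Ex_1$ is the same under both hypotheses, and $z\ge1/2$. Let $\rho=\omega/\operatorname{tr}\omega$, and let $\sigma$ be maximally mixed on $\mathbb C^{2D}$.

*The hypotheses are hard to distinguish.* Change the laws of the $x_j$ one at a time. By invariance of Haar measure, we may first apply an independent Haar unitary to the subspace carrying $x_j$ and the $D$ eigenvalues $a$. That block becomes $aI+(x_j-a)vv^*$.

The Poisson sample of a direct sum is obtained by randomly interleaving the Poisson samples of its summands. So Lemma 10 and data processing bound each change in $\mathbb E\,\Gamma_{n'}(\omega)$ by $2^{1-k}$. The total change is at most $D2^{1-k}\le0.1$ in trace norm. The two error probabilities of any test therefore sum to at least $0.95$.

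*The fidelities are separated.* We have
$$F(\rho,\sigma)=\frac V{\sqrt{\operatorname{tr}\omega}},\qquad V=\frac{\sum_j\sqrt{x_j}+D\sqrt a}{\sqrt{2D}}\le\sqrt{2DB}.$$
By Lemma 9, the two means of $V$ differ by $G\gtrsim\sqrt{DB}/k\asymp\sqrt\psi$. Under either hypothesis,
$$\operatorname{Var}V\lesssim\frac B{k^2}\lesssim\frac{G^2}D,\qquad\mathbb E\operatorname{tr}\omega=1,\qquad\operatorname{Var}(\operatorname{tr}\omega)\lesssim\frac{k^2}D .$$
Since $\operatorname{tr}\omega\ge1/2$, it follows that $\mathbb E(F-V)^2\lesssim G^2k^4/D$. For large $d$, then, $F$ is within $G/4$ of $\mathbb EV$ with probability at least $0.95$.

Finally, $\Gamma_{n'}(\omega)$ contains at least $n$ copies of $\rho$ except with probability at most $0.06$, and $\sigma$ is known. Suppose an estimator had error below $G/4$ with probability at least $2/3$ for every pair of states. It would give a test whose error under each hypothesis is at most $1/3+0.05+0.06<0.45$, a contradiction. ∎

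## Appendix A: Proof of Lemma 9

Let $J(\vartheta)$ be the Jackson kernel, proportional to $(\sin(k\vartheta/2)/\sin(\vartheta/2))^4$ and normalized to have mean $1$ on the circle. It is a trigonometric polynomial of degree $2k-2$ with nonnegative Fourier coefficients.

Its normalizing constant is $k(2k^2+1)/3$. Hence $J(0)\ge k$, and the mean of $\sin^2(\vartheta/2)J(\vartheta)$ is at most $3/(2k^2)$.

Put $m=3k$ and $\vartheta_j=\pi j/m$ for $0\le j<2m$. For $i\in\{0,1\}$, let $\nu_i$ place mass $J(\vartheta_j)/m$ at $\sin^2(\vartheta_j/2)$ for each $j\equiv i\pmod2$.

Each of the two grids integrates trigonometric polynomials of degree below $m$ exactly. So both $\nu_i$ are probability measures, their first $k$ moments agree, and their mean is as claimed.

Now let $Q(\vartheta)=|\sin(\vartheta/2)|J(\vartheta)$. Averaging its Fourier series over the two grids gives
$$\mathbb E_{\nu_0}\sqrt x-\mathbb E_{\nu_1}\sqrt x=2\sum_{l\text{ odd}}\hat Q(lm).$$
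The $l$th Fourier coefficient of $|\sin(\vartheta/2)|$ is $-2/(\pi(4l^2-1))$, which is negative for $l\ne0$. Since $\hat J\ge0$ is supported in $(-2k,2k)$, every term of the sum is negative. Moreover,
$$|\hat Q(m)|\ge\frac{2J(0)}{4\pi(5k)^2}\ge\frac1{50\pi k}.\qquad∎$$
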